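\documentclass[10pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\mE}{\mathscr{E}}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\nt}[1]{[\![#1]\!]}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1.}\par\nopagebreak\smallskip\noindent}

\begin{document}

\title[Prandtl equations with transport noise]
{On the global existence of weak solutions to the Prandtl equations with transport noise}
\author{Claude}
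\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the unsteady Prandtl equations in two and three dimensions, perturbed by a random uniform shear of arbitrarily small intensity, have global weak solutions for all bounded initial data that approach the outer flow in $L^2$. The data need not be monotone, analytic, or small. The noise is of transport type and dissipates no entropy. Without it, the system is ill-posed in Sobolev spaces, and weak solutions for general data are not known to exist. The proof uses the entropy balance in a second-order and a first-order form, linked by parabolic regularity in the normal direction. It shows that the stream function gains more than half a tangential derivative, which is enough to define the nonlinear term and to pass to the limit in it.
\end{abstract}

\maketitle

\section{Introduction}

We consider the Prandtl system with a Stratonovich transport noise,
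\begin{equation}\label{prandtl}
\begin{aligned}
&\pa_t u+u\cdot\nabla_x u+v\,\pa_y u
+\eps y\sum_{j=1}^d\pa_{x_j}u\circ\dot W_j=\pa_y^2u+U'(t),\\
&\Div_x u+\pa_y v=0,\\
&u|_{y=0}=0,\quad v|_{y=0}=0,\quad u|_{y=\infty}=U(t),\quad u|_{t=0}=u_0,
\end{aligned}
\end{equation}
for $t>0$ and $(x,y)\in\Pi:=\T^d\times(0,\infty)$, where $\T=\R/2\pi\mathbb Z$. The unknowns are the tangential velocity $u\in\R^d$ and the normal velocity $v\in\R$, and $W$ is a standard Wiener process in $\R^d$. The physical cases are $d=1$ and $d=2$, but the value of $d$ plays no role below. Our assumptions are:
\begin{itemize}
\item[({\bf a})] $\eps\neq0$, and $U\in W^{1,\infty}_{\loc}([0,\infty);\R^d)$.
\item[({\bf b})] $u_0\in L^\infty(\Pi;\R^d)$ and $u_0-U(0)\in L^2(\Pi;\R^d)$.
\end{itemize}

For $\eps=0$, the system describes the boundary layer of a slightly viscous fluid along a flat wall. The outer flow is $U$, and the pressure gradient $-U'$ may have either sign. The stochastic term is advection by a random uniform shear, a standard model in turbulent transport \cite{Majda}. It is the leading term at the wall of a tangential perturbation that respects the no-slip condition. Since it only translates each slice $\{y=\text{const}\}$, it conserves $\int S(u)\,dx$ for every function $S$.

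Each component of $u$ solves an anisotropic degenerate parabolic equation, with diffusion in $y$ only. The difficulty lies in the normal velocity,
\begin{equation}\label{stream}
v=-\Div_x\psi,\qquad \psi(t,x,y):=\int_0^y u(t,x,y')\,dy',
\end{equation}
which costs a full derivative in the directions that have no diffusion. The natural bounds, $u\in L^\infty$ and $\pa_yu\in L^2$, do not even give a meaning to the product $uv$.

Global solvability of the unsteady system is among the open problems of Oleinik and Samokhin \cite{OS}. The deterministic theory rests on one of two hypotheses. The first is monotonicity in $y$. For $d=1$, it gives local well-posedness \cite{OS,AWXY,MW} and, under a favourable pressure gradient, the global weak solutions of Xin and Zhang \cite{XZ}. For $d=2$, see \cite{LWY2} for flows with a special structure. The second hypothesis is analytic or Gevrey regularity in $x$. It gives local solutions \cite{SC,DG,LMY}, and global ones for small data \cite{PZ}. Outside these classes the problem is ill-posed in Sobolev spaces \cite{GD,GN}, for $d=2$ even near monotone shear flows \cite{LWY1}, and smooth solutions can blow up \cite{EE}. To our knowledge, no weak solutions have been constructed for general data, even for a short time.

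Transport noise is known to restore well-posedness for some equations \cite{FGP,CM} and to improve averaging lemmas \cite{LPS2,GS}. It is natural to ask whether it can also make up for the loss of a derivative in \eqref{stream}. The stochastic inviscid primitive equations suffer from the same loss, and the results for them in \cite{HL,HLL} are set in analytic or Gevrey classes. We show that for \eqref{prandtl} the noise does make up for the loss, for all bounded data. The notion of solution is given in Definition \ref{def:sol}.

\begin{theorem}\label{thm:main}
Suppose that {\rm({\bf a})} and {\rm({\bf b})} hold. Then \eqref{prandtl} has a martingale entropy solution on $[0,\infty)$. For all $T>0$, $s<\frac38$ and $a<\frac9{16}$, it satisfies
\[
e^{-y}u\in L^2\bigl(\Omega\times(0,T);H^s_xL^2_y\bigr),\qquad
e^{-y}\psi\in L^2\bigl(\Omega\times(0,T);H^a_xH^{1/2}_y\bigr).
\]
\end{theorem}

\begin{remark}
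The theorem settles the existence problem for every $\eps\ne0$. It does not settle the deterministic problem $\eps=0$, because our bounds degenerate as $\eps\to0$. We do not claim uniqueness.
\end{remark}

The proof adapts an idea of Erceg, Karlsen, and Mitrovi\'c \cite{EKM}, which goes back to \cite{EM}. They use the kinetic formulation of a degenerate parabolic equation in two forms. The $L^2$ bound on the diffusive gradient \cite{CP} turns the second-order term into the divergence of an $L^2$ field. This divergence is a small source at frequencies that lie within a power-law neighbourhood of the kernel of the diffusion matrix. There the first-order form is used, and elsewhere the diffusion itself gives regularity. We make the same splitting. At tangential frequency $N$, the threshold for the normal frequency is $N^{3/8}$.

In two respects our situation is different. First, the non-degeneracy comes from the random shear rather than from the flux. We extract it by applying It\^o's formula to a quadratic functional, a device taken from the work on Kraichnan noise in \cite{CM,GGM}. The resulting transfer of regularity from $y$ to $x$ is a stochastic analogue of that in \cite{Hormander,Bouchut}. Second, the drift $v$ is only a distribution, and it is controlled by nothing except the norm being estimated. Even the dissipation bound depends on that norm, evaluated on $u^2$. We therefore estimate all velocity averages at once and close the estimate by absorption.

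Section \ref{sec:background} introduces the solution concept, the approximate problem, and its kinetic equations. Section \ref{sec:regularity} proves the uniform regularity estimate, and Section \ref{sec:existence} deduces Theorem \ref{thm:main}. Section \ref{sec:discussion} contains some consequences and comments.

\section{Background material}\label{sec:background}

\subsection{Stochastic framework and function spaces}

Let $(\Omega,\mathcal F,\{\mathcal F_t\},P)$ be a stochastic basis that carries $W$, with expectation $E$. For a function $f(t,x,y)$, we write
\[
\tilde f(t,x,y):=f(t,x+\eps yW_t,y),\qquad
f^W(t,x,y):=f(t,x-\eps yW_t,y).
\]
Following \cite{LPS1}, we understand the Stratonovich equation $\pa_tf+\eps y\nabla_xf\circ\dot W=G$ as the pathwise identity $\pa_t\tilde f=\tilde G$. The usual It\^o form is recovered in Section \ref{sec:discussion}.

Functions on $\Pi$ are extended by zero to $\T^d\times\R$, and $\int$ without limits denotes the integral over this set. Let $(k,\eta)\in\mathbb Z^d\times\R$ be dual to $(x,y)$, and let $\langle\cdot\rangle=(1+|\cdot|^2)^{1/2}$. The space $H^{a,b}=H^a_xH^b_y$ has the norm
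\[
\norm{f}_{a,b}:=\norm{\langle D_x\rangle^a\langle D_y\rangle^bf}_{L^2(\T^d\times\R)}.
\]
Throughout, $\phi(y):=e^{-y}$. For a fixed but arbitrary $T<\infty$, we put
\[
\nt{f}_{a,b}^2:=E\int_0^T\norm{\phi f(t)}_{a,b}^2\,dt,\qquad
M:=1+\norm{u_0}_{L^\infty}+\int_0^T|U'|\,dt.
\]

\begin{lemma}\label{lem:spaces}
Let $u$, $w$, $f$ be bounded functions on $\Pi$, and define $\psi$ and $v$ by \eqref{stream}.
\begin{itemize}
\item[i)] $\norm{\phi\psi}_{a,b+1}=\norm{\phi u}_{a,b}$ and $\norm{\phi v}_{a-1,b+1}\le\norm{\phi u}_{a,b}$.
\item[ii)] Suppose that $\phi u,\phi w\in H^{1/2,-1/2}$ and $\phi^{-2}G\in C^1_b(\T^d\times\R)$. Then the pairing $\langle vw,G\rangle:=\langle\phi v,(\phi^{-2}G)\,\phi w\rangle$ is well defined, and
\begin{equation}\label{product}
|\langle vw,G\rangle|\lesssim
\norm{\phi^{-2}G}_{C^1}\norm{\phi u}_{\frac12,-\frac12}\norm{\phi w}_{\frac12,-\frac12}.
\end{equation}
It equals $\int vwG$ when $\phi v\in L^2$.
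\item[iii)] $\norm{\phi f}^2_{2a/3,0}\le\norm{\phi f}^2_{a,-1/2}+\norm{\phi f}^2_{0,1}$ for $a\ge0$.
\item[iv)] $\norm{\phi fw}_{1/3,0}\lesssim\norm{f}_{L^\infty}\norm{\phi w}_{1/3,0}+\norm{w}_{L^\infty}\norm{\phi f}_{1/3,0}$.
\item[v)] For functions of one variable, $\norm{Gg}_{H^{1/2}(\R)}\lesssim\norm{G}_{C^{3/5}(\R)}\norm{g}_{H^{1/2}(\R)}$.
\end{itemize}
\end{lemma}

\begin{proof}
Part i) follows from $(1+\pa_y)(\phi\psi)=\phi u$ and $|1+i\eta|=\langle\eta\rangle$.

By i), $\phi v$ belongs to $H^{-1/2,1/2}$, the dual of $H^{1/2,-1/2}$. Multiplication by a $C^1_b$ function is bounded on $H^{1,0}$ and on $H^{0,-1}$, hence on $H^{1/2,-1/2}$ by interpolation. This proves ii).

For iii), note that $\langle k\rangle^{4a/3}\le\langle k\rangle^{2a}\langle\eta\rangle^{-1}+\langle\eta\rangle^2$. Indeed, the first term suffices when $\langle\eta\rangle\le\langle k\rangle^{2a/3}$, and the second suffices otherwise.

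Parts iv) and v) follow from the Leibniz rule for differences in the Gagliardo seminorm. In v), one uses $\int_{|h|<1}|h|^{6/5-2}\,dh<\infty$.
\end{proof}

\subsection{Entropy solutions}

\begin{definition}\label{def:sol}
A martingale entropy solution of \eqref{prandtl} consists of a stochastic basis, an $\{\mathcal F_t\}$-Wiener process $W$, and a progressively measurable process $u$ with the following properties, for every $T<\infty$ and $i=1,\dots,d$.
\begin{itemize}
\item[i)] $|u_i|\le M$ for $t\le T$, $u|_{y=0}=0$, and
\begin{equation}\label{energy}
E\Bigl[\operatorname*{ess\,sup}_{t\le T}\norm{u-U}^2_{L^2(\Pi)}
+\int_0^T\norm{\pa_yu}^2_{L^2(\Pi)}\,dt\Bigr]<\infty.
\end{equation}
\item[ii)] For every convex $S\in C^2(\R)$ with $S(0)=0$, we have $\nt{S(u_i)}_{1/2,-1/2}<\infty$.
\item[iii)] For every such $S$ and every $0\le\varphi\in C_c^\infty([0,T)\times\Pi)$, almost surely,
\begin{equation}\label{entropy}
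\begin{aligned}
&\int S(u_{0,i})\varphi(0)
+\int_0^T\!\!\int S(u_i)\Bigl((\pa_t\varphi)^W+u\cdot\nabla_x\varphi^W+\pa_y^2\varphi^W\Bigr)\,dt\\
&\quad+\int_0^T\bigl\langle vS(u_i),\pa_y\varphi^W\bigr\rangle\,dt
\ge\int_0^T\!\!\int\Bigl(S''(u_i)|\pa_yu_i|^2-S'(u_i)U_i'\Bigr)\varphi^W\,dt,
\end{aligned}
\end{equation}
where $v$ is given by \eqref{stream}.
\end{itemize}
\end{definition}

The choices $S(\lambda)=\pm\lambda$ give the weak form of \eqref{prandtl}. The condition at $y=\infty$ is contained in \eqref{energy}.

\subsection{The approximate problem}

Fix $\zeta\in C_c^\infty(\R)$ with $\zeta=1$ near $0$, and let $\omega_\kappa$, $0<\kappa<1$, be a standard mollifier in $x$. We delay, mollify and truncate the advecting velocity by setting
\[
\psi^\sharp(t):=\zeta(\kappa y)\,\omega_\kappa*\psi(t-\kappa),\qquad
u^\sharp=\mathcal R_\kappa u:=\pa_y\psi^\sharp,\qquad
v^\sharp:=-\Div_x\psi^\sharp,
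\]
with $\psi^\sharp(t):=0$ for $t<\kappa$. The field $(u^\sharp,v^\sharp)$ is divergence free and has compact support in $y$. Moreover, $v^\sharp$ is related to $u^\sharp$ by \eqref{stream}.

If $|u_i|\le M$, then $|\psi|\lesssim My$. Hence
\begin{equation}\label{sharp-sup}
|u^\sharp|\lesssim M,\qquad|v^\sharp|\lesssim M\kappa^{-2}.
\end{equation}
Multiplication by $\zeta(\kappa y)$ is bounded on each $H^{a,b}$, uniformly in $\kappa$, and it tends strongly to the identity. By Lemma \ref{lem:spaces} i), we therefore have, for each path,
\begin{equation}\label{sharp}
\int_0^T\Bigl(\norm{\phi u^\sharp}_{a,b}^2+\norm{\phi v^\sharp}^2_{a-1,b+1}\Bigr)dt
\lesssim\int_0^T\norm{\phi u}_{a,b}^2\,dt.
\end{equation}
For the same reason, $\nt{\mathcal R_\kappa f-f}_{a,b}\to0$ as $\kappa\to0$ whenever $\nt f_{a,b}<\infty$.

The approximate problem is
\begin{equation}\label{approx}
\pa_tu+u^\sharp\cdot\nabla_xu+v^\sharp\pa_yu+\eps y\nabla_xu\circ\dot W
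=\pa_y^2u+\kappa\Delta_xu+U',
\end{equation}
with the initial and boundary conditions of \eqref{prandtl}. Fix a smooth $\chi:\R\to[0,1]$ that vanishes for $y\le\frac12$ and equals $1$ for $y\ge1$.

\begin{lemma}\label{lem:approx}
Problem \eqref{approx} has an adapted solution $u=u_\kappa$ on $[0,\infty)$. For each path and each $T$, it satisfies $|u_i|\le M$ on $[0,T]$ and
\[
\tilde u-U\chi\in C\bigl([0,T];L^2(\Pi)\bigr)\cap L^2\bigl(0,T;H^1_0(\Pi)\bigr).
\]
\end{lemma}

\begin{proof}
With $D:=\pa_y-\eps W_t\cdot\nabla_x$, equation \eqref{approx} reads
\[
\pa_t\tilde u+\widetilde{u^\sharp}\cdot\nabla_x\tilde u+\widetilde{v^\sharp}D\tilde u
=D^2\tilde u+\kappa\Delta_x\tilde u+U'.
\]
On $[n\kappa,(n+1)\kappa]$, the drift is determined by the solution at earlier times. It is divergence free and, by \eqref{sharp-sup}, bounded. For each path we thus have a linear, uniformly parabolic problem for $\tilde u-U\chi$, with initial datum and source in $L^2$. It has a unique energy solution. This solution depends measurably on the coefficients, and only on their past, so it is adapted.

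Put $m(t):=\norm{u_0}_{L^\infty}+\int_0^t|U'|$. Since $m\ge|U|$, the function $(\pm\tilde u_i-m(t))^+$ is an admissible test function. Testing with it gives $|u_i|\le m(t)$, so the construction can be repeated on the next interval.
\end{proof}

\subsection{The two forms of the kinetic equation}

Let $\mE$ be the set of convex $S\in C^2(\R)$ such that
\[
S(0)=S'(0)=0,\qquad|S'|\le1\ \text{ on }[-M,M].
\]
Fix $S\in\mE$ and $i$, and put $\rho:=S'$. The kinetic function $h=\mathbf 1_{\lambda<u_i}-\mathbf 1_{\lambda<0}$ has the velocity average
\[
w:=\int_\R h\,\rho(\lambda)\,d\lambda=S(u_i),\qquad 0\le w\le M.
\]
Let $\varphi\in C_c^\infty(\T^d\times\R)$. Since $\rho(0)=0$, the function $\rho(\tilde u_i)\varphi$ is an admissible test function in \eqref{approx}, even if $\varphi$ does not vanish on the wall. The chain rule for energy solutions gives the second-order equation
\begin{equation}\label{second}
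\pa_tw+\eps y\nabla_xw\circ\dot W+\Div_x(u^\sharp w)+\pa_y(v^\sharp w)
-\pa_y^2w-\kappa\Delta_xw=\rho(u_i)U_i'-\mu,
\end{equation}
where
\[
\mu:=S''(u_i)\bigl(|\pa_yu_i|^2+\kappa|\nabla_xu_i|^2\bigr)\ge0.
\]
This equation holds on all of $(0,T)\times\T^d\times\R$, with no boundary term.

Now set $\beta:=\pa_yw=\rho(u_i)\pa_yu_i$ and $\beta_\kappa:=\kappa\nabla_xw$. Then \eqref{second} takes the first-order form $\pa_t\tilde w=\tilde\Lambda$, where
\begin{equation}\label{first}
\Lambda:=-\Div_x\bigl(u^\sharp w-\beta_\kappa\bigr)-\pa_y\bigl(v^\sharp w-\beta\bigr)+\rho(u_i)U_i'-\mu.
\end{equation}
We use \eqref{second} to bound $\beta$, $\beta_\kappa$ and $\mu$, and then treat these as sources in \eqref{first}. In both forms, test functions that decay exponentially as $y\to\infty$ are allowed.

\section{The regularity result}\label{sec:regularity}

In this section, constants may depend on $d$, $\eps$, $T$, $M$ and $\norm{U'}_{L^\infty(0,T)}$. Unless indicated, they do not depend on $\kappa$, $S$, or the frequency parameters.

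\begin{theorem}\label{thm:reg}
Let $u$ be the solution from Lemma \ref{lem:approx}, and let $a<\frac9{16}$. Then
\[
\nt u_{0,1}+\nt u_{a,-1/2}+\sup_{S\in\mE}\max_i\nt{S(u_i)}_{a,-1/2}\le C_a,
\]
with $C_a$ independent of $\kappa$.
\end{theorem}

\begin{proof}
Put
\[
r:=\tfrac59,\qquad X:=\sup_{S\in\mE}\max_i\nt{S(u_i)}_{r,-1/2},\qquad Z:=1+X^2.
\]
The functions $\lambda^\pm$ are uniform limits of elements of $\mE$. Hence Fatou's lemma gives $\nt u_{r,-1/2}\lesssim X$, and likewise for any other exponent in place of $r$.

The proof has five steps. Step I bounds the dissipation in terms of $Z$. Step II derives an identity in which the noise produces a coercive term. Steps III and IV estimate the remaining terms of that identity by $Z$, and Step V absorbs them.

\step{I}
Test \eqref{second} with $\phi^2$, which is invariant under the shear. Since $w\ge0$, we get
\begin{equation}\label{mass}
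\int_0^T\!\!\int\phi^2\mu\,dt\le\int\phi^2w(0)
+\int_0^T\!\!\int\phi^2\bigl(4w+\rho(u_i)U_i'-2v^\sharp w\bigr)\,dt.
\end{equation}
First take $S(\lambda)=\lambda^2/(2M)$ and use \eqref{sharp-sup}. This gives $\nt{\nabla_xu}_{0,0}\le C(\kappa)$. As $|\nabla_xS(u_i)|\le|\nabla_xu_i|$ for all $S\in\mE$, it follows that
\begin{equation}\label{finite}
X<\infty.
\end{equation}

For a bound that is uniform in $\kappa$, we estimate the last term of \eqref{mass} by \eqref{product} and \eqref{sharp}. Since $r>\frac12$, this gives
\begin{equation}\label{mu}
E\int_0^T\!\!\int\phi^2\mu\,dt\lesssim Z\qquad\text{for all }S\in\mE.
\end{equation}
The choice $S(\lambda)=\lambda^2/(2M)$ now yields the parabolic regularity
\[
\nt u^2_{0,1}+\kappa\nt{\nabla_xu}^2_{0,0}\lesssim Z.
\]
We combine this with \eqref{sharp} and Lemma \ref{lem:spaces} iii), noting that $2r/3>1/3$. For every $w=S(u_i)$ with $S\in\mE$, we obtain
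\begin{equation}\label{toolbox}
\nt w^2_{0,1}+\kappa\nt{\nabla_xw}^2_{0,0}+\nt w^2_{\frac13,0}+\nt w^2_{r,-\frac12}
+\nt{u^\sharp}^2_{\frac13,0}+\nt{v^\sharp}^2_{r-1,\frac12}\lesssim Z.
\end{equation}

\step{II}
Fix $S\in\mE$ and $i$, and write $g:=\phi w$. Choose a smooth radial function $\varrho$, supported in $\{\frac12\le|k|\le2\}$, such that $\sum_N\varrho(k/N)^2=1$ for $|k|\ge1$. Here and below, $N$ runs over $1,2,4,\dots$. Let $\Delta_N$ and $Q_N$ be the Fourier multipliers in $x$ with symbols
\[
\varrho(k/N)\qquad\text{and}\qquad q_N(k):=N^2|k|^{-2}\varrho(k/N)^2.
\]
Their convolution kernels are bounded in $L^1(\T^d)$, uniformly in $N$.

Next, choose an even function $0\le\theta\in C_c^\infty((-\frac12,\frac12))$ of integral one. Put
\[
\theta_\ell:=\ell\,\theta(\ell\,\cdot),\qquad\Theta:=\theta*\theta,\qquad
c_0:=\norm\theta_{L^2}^2/\norm{\theta'}_{L^2}^2,
\]
so that $\Theta(0)+c_0\Theta''(0)=0$. For $1\le\ell\le L:=N^{3/8}$, define
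\begin{equation}\label{kernel}
K(y):=\frac{\Theta(\ell y)+c_0\Theta''(Ly)}{y^2}.
\end{equation}
This kernel is even and supported in $[-1,1]$. It can be written as $\ell^2K_1(\ell y)+L^2K_2(Ly)$, where
\[
K_1(y)=\frac{\Theta(y)-\Theta(0)}{y^2},\qquad
K_2(y)=\frac{c_0\Theta''(y)+\Theta(0)}{y^2}.
\]
Both functions are smooth, and they are integrable together with all their derivatives. Therefore
\begin{equation}\label{kernel-bounds}
\norm{K^{(j)}}_{L^1(\R)}\lesssim L^{1+j},\qquad j=0,1,2.
\end{equation}
Since $\Theta(\ell y)=\ell^{-1}\theta_\ell*\theta_\ell(y)$ and $\Theta''(Ly)=L^{-3}(\theta_L*\theta_L)''(y)$, every $f\in H^1(\R)$ satisfies
\begin{equation}\label{coercive}
\iint(y-y')^2K(y-y')f(y)\overline{f(y')}\,dy\,dy'
=\frac1\ell\norm{\theta_\ell*f}^2_{L^2}-\frac{c_0}{L^3}\norm{\theta_L*f'}^2_{L^2}.
\end{equation}
This identity carries out the frequency splitting. The first term controls the normal frequencies up to $\ell$. The second term is paid for by the dissipation.

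Consider the functional
\[
\mathcal J(t):=\int g\,\Gamma,\qquad\text{where}\quad\Gamma:=L^{-1}K*_yQ_Ng.
\]
By \eqref{kernel-bounds}, $|\mathcal J|\lesssim\norm g^2_{L^2}\lesssim1$. Let $g_k$ and $\tilde g_k$ be the Fourier coefficients of $g$ and $\tilde g$ in $x$, normalized so that Parseval's identity has constant one. Then $g_k=e^{-i\eps yk\cdot W_t}\tilde g_k$. Hence $\mathcal J(t)=F(\tilde g(t),W_t)$, where
\[
F(f,b):=\frac1L\sum_kq_N(k)\iint K(y-y')\,e^{-i\eps(y-y')k\cdot b}
f_k(y)\overline{f_k(y')}\,dy\,dy'.
\]
The sum is finite and $K\in C_c^\infty(\R)$. So $F$ is a smooth function of $b\in\R^d$ and of finitely many $f_k\in H^{-1}(\R)$.

By \eqref{first} and the embedding $L^1(\R)\subset H^{-1}(\R)$, each $\tilde g_k$ is absolutely continuous in time with values in $H^{-1}(\R)$. We can thus apply It\^o's formula in Hilbert spaces \cite{DPZ}. It produces three terms:
\begin{itemize}
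\item The derivative in $f$ contributes $2\langle\Lambda,\phi\Gamma\rangle\,dt$.
\item The stochastic integral has a bounded integrand, and hence mean zero.
\item The operator $\frac12\Delta_b$ multiplies the kernel by $-\frac12\eps^2|k|^2(y-y')^2$.
\end{itemize}
Taking expectations and using \eqref{coercive}, we arrive at
\begin{equation}\label{ito}
\begin{aligned}
&\frac{\eps^2N^2}{2L}\,E\int_0^T\Bigl(\frac1\ell\norm{\theta_\ell*\Delta_Ng}^2_{L^2}
-\frac{c_0}{L^3}\norm{\theta_L*\pa_y\Delta_Ng}^2_{L^2}\Bigr)dt\\
&\qquad=\mathcal J(0)-E\mathcal J(T)+2E\int_0^T\langle\Lambda,\phi\Gamma\rangle\,dt.
\end{aligned}
\end{equation}
In the next two steps we show that
\begin{equation}\label{goal}
E\int_0^T|\langle\Lambda,\phi\Gamma\rangle|\,dt\lesssim N^{1/2}Z.
\end{equation}

\step{III}
We first record some properties of $\Gamma$. Its tangential frequencies lie in $\{N/2\le|k|\le2N\}$. By \eqref{kernel-bounds}, the map $g\mapsto\Gamma$ is a uniformly bounded Fourier multiplier, so $\norm\Gamma_{a,b}\lesssim\norm g_{a,b}$ for all $a,b$. Moreover,
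\begin{equation}\label{Gamma0}
\Gamma=\phi\,\Gamma_0,\qquad\Gamma_0:=L^{-1}(e^yK)*_yQ_Nw,\qquad
\norm{\pa_y^j\Gamma_0}_{L^\infty}\lesssim L^j\quad(j=0,1,2).
\end{equation}
The last bound uses \eqref{kernel-bounds}, the support of $K$, and $0\le w\le M$. Note that the test function $\phi\Gamma=\phi^2\Gamma_0$ carries two powers of the weight.

\smallskip\noindent\underline{The source terms in \eqref{first}.}
By \eqref{Gamma0},
\[
\Bigl|\int\bigl(\rho(u_i)U_i'-\mu\bigr)\phi\Gamma\Bigr|\lesssim1+\int\phi^2\mu.
\]

\smallskip\noindent\underline{The diffusive terms.}
We have $\phi\beta=\pa_yg+g$ and $\pa_y(\phi\Gamma)=\phi(\pa_y\Gamma-\Gamma)$. Therefore
\[
\Bigl|\int\beta\,\pa_y(\phi\Gamma)\Bigr|+\Bigl|\int\beta_\kappa\cdot\nabla_x(\phi\Gamma)\Bigr|
\lesssim\norm g_{0,1}^2+\kappa\norm{\nabla_xg}_{L^2}^2.
\]

\smallskip\noindent\underline{The tangential transport term.}
By Lemma \ref{lem:spaces} iv) and \eqref{sharp-sup},
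\[
\Bigl|\int\phi\,w\,u^\sharp\cdot\nabla_x\Gamma\Bigr|
\le\norm{\phi wu^\sharp}_{\frac13,0}\norm{\nabla_x\Gamma}_{-\frac13,0}
\lesssim N^{1/3}\bigl(\norm g_{\frac13,0}+\norm{\phi u^\sharp}_{\frac13,0}\bigr)\norm g_{\frac13,0}.
\]

By \eqref{mu} and \eqref{toolbox}, these three groups of terms contribute at most $CN^{1/3}Z$ to \eqref{goal}.

\step{IV}
It remains to estimate the normal transport term
\[
\int v^\sharp w\,\pa_y(\phi\Gamma)=\int\Xi\,V\,g,\qquad
V:=\phi v^\sharp,\quad\Xi:=\pa_y\Gamma_0-2\Gamma_0.
\]
The tangential frequencies of $\Xi$ satisfy $|k|\le2N$. We have $\phi\,\Xi=\pa_y\Gamma-\Gamma$. Also, \eqref{Gamma0} gives $|\Xi|\lesssim L$ and $|\pa_y\Xi|\lesssim L^2$. Hence
\begin{equation}\label{Xi}
\norm{\phi\,\Xi}_{L^2}\lesssim\norm g_{0,1},\qquad
\sup_x\norm{\Xi(x,\cdot)}_{C^{3/5}(\R)}\lesssim L^{8/5}=N^{3/5}.
\end{equation}
Write $V=V_0+\sum_{N'\ge8N}V_{N'}$, with $N'$ dyadic. Here $V_0$ and $V_{N'}$ are the orthogonal projections of $V$ onto $\{|k|<8N\}$ and $\{N'\le|k|<2N'\}$.

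\smallskip\noindent\underline{Low frequencies of $V$.}
Using $g=\phi w$ and $0\le w\le M$, we find
\[
\Bigl|\int\Xi\,V_0\,g\Bigr|\le M\norm{\phi\,\Xi}_{L^2}\norm{V_0}_{L^2}
\lesssim N^{1-r}\norm g_{0,1}\norm V_{r-1,\frac12},
\]
and $1-r=\frac49<\frac12$.

\smallskip\noindent\underline{High frequencies of $V$.}
The tangential frequencies of $\Xi V_{N'}$ lie in $\{N'/2\le|k|\le3N'\}$. We may thus replace $g$ by its projection $g_{(N')}$ onto this set. Apply Lemma \ref{lem:spaces} v) for each $x$, and then the Cauchy--Schwarz inequality in $x$. With \eqref{Xi}, this gives
\begin{align*}
\Bigl|\int\Xi\,V_{N'}\,g\Bigr|
&\lesssim N^{3/5}\norm{V_{N'}}_{0,\frac12}\norm{g_{(N')}}_{0,-\frac12}\\
&\lesssim N^{3/5}(N')^{1-2r}\norm V_{r-1,\frac12}\norm g_{r,-\frac12}.
\end{align*}
Since $1-2r=-\frac19$, the sum over $N'\ge8N$ converges. It is bounded by
\[
CN^{22/45}\norm V_{r-1,\frac12}\norm g_{r,-\frac12},
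\]
and $\frac{22}{45}<\frac12$.

In view of \eqref{toolbox}, this completes the proof of \eqref{goal}.

\step{V}
Insert \eqref{goal} and \eqref{toolbox} into \eqref{ito}. Since $LN^{-3/2}=L^{-3}=N^{-9/8}$, we obtain
\begin{equation}\label{block}
\frac1\ell\,E\int_0^T\norm{\theta_\ell*\Delta_Ng}^2_{L^2}\,dt\lesssim N^{-9/8}Z,
\qquad1\le\ell\le L.
\end{equation}
For $|\eta|\le2\ell$, the symbol of convolution with $\theta_\ell$ is at least $\cos1$. For $|\eta|>L$, we have $\langle\eta\rangle^{-1}\le L^{-3}\eta^2$. Consequently, every $f\in H^1(\R)$ satisfies
\[
\norm f^2_{H^{-1/2}(\R)}\lesssim
\sum_{\ell\text{ dyadic},\ 1\le\ell\le L}\frac1\ell\norm{\theta_\ell*f}^2_{L^2}
+L^{-3}\norm{f'}^2_{L^2}.
\]
Together with \eqref{block} and \eqref{toolbox}, this yields
\begin{equation}\label{block2}
E\int_0^T\norm{\Delta_Ng}^2_{0,-1/2}\,dt\lesssim N^{-9/8}\log(2N)\,Z.
\end{equation}

We use \eqref{block2} for $N>N_0$. For the remaining frequencies, including $k=0$, we use $\norm g_{L^2}\lesssim1$. Note that $2r-\frac98=-\frac1{72}$. Taking the supremum over $S$ and $i$, we get
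\[
X^2\le CN_0^{2r}+C(1+X^2)\sum_{N>N_0}N^{-1/72}\log(2N).
\]
The series over dyadic $N$ converges. Choose $N_0$ so that $C$ times its tail is at most $\frac12$. By \eqref{finite}, we can then absorb the last term and conclude that $Z\lesssim1$.

The bound on $\nt u_{0,1}$ now follows from Step I. The other bounds follow by multiplying \eqref{block2} by $N^{2a}$ and summing, which is possible because $2a<\frac98$.
\end{proof}

\section{The existence result}\label{sec:existence}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $u_\kappa$ be the approximate solutions from Lemma \ref{lem:approx}. We keep the notation $r=\frac59$.

\step{I}
We first prove that \eqref{energy} holds uniformly in $\kappa$. Drop the index $\kappa$, and put $e:=\frac12|u-U|^2$. The difference $u-U$ solves \eqref{approx} without the source $U'$. Testing with $\chi(u-U)$ in the moving frame gives
\[
\int\chi e(t)+\int_0^t\!\!\int\chi|\pa_yu|^2
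\le\int\chi e(0)+\int_0^t\!\!\int\chi''e+\int_0^t\!\!\int\chi'v^\sharp e.
\]
The first two terms on the right are bounded by ({\bf b}) and the maximum principle.

In the last term, write $e=\frac12|u|^2-U\cdot u+\frac12|U|^2$. The part $\frac12|U|^2$ drops out, because $v^\sharp$ has zero mean in $x$. By \eqref{product} and \eqref{sharp}, the rest is at most
\[
C\int_0^T\Bigl(\norm{\phi u}^2_{\frac12,-\frac12}+\norm{\phi|u|^2}^2_{\frac12,-\frac12}\Bigr)dt.
\]
The expectation of this quantity is bounded by Theorem \ref{thm:reg}. The strip $\{y\le1\}$ is covered by the bounds on $\nt u_{0,1}$ and $\norm u_{L^\infty}$.

\step{II}
Next we prove tightness. Set
\[
Y_\kappa:=\int_0^T\Bigl(\norm{\phi u_\kappa}^2_{r,-1/2}+\norm{\phi u_\kappa}^2_{0,1}\Bigr)dt.
\]
By Theorem \ref{thm:reg}, $EY_\kappa\le C$. Let $Q=\T^d\times(1/n,n)$ and $m>(d+5)/2$. The shear is a smooth, volume-preserving diffeomorphism of $Q$, with derivatives controlled by $W^*:=\sup_{t\le T}|W_t|$. We claim that
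\[
\norm{\tilde u_\kappa}^2_{L^2(0,T;H^{1/3}(Q))}
+\norm{\pa_t\tilde u_\kappa}_{L^1(0,T;H^{-m}(Q))}\le C(n,W^*)(1+Y_\kappa),
\]
with $C(n,\cdot)$ nondecreasing. The first norm is bounded by Lemma \ref{lem:spaces} iii). For the second, test the conservative form of \eqref{approx} with $\varphi^W$, where $\varphi\in C_c^\infty(Q)$. By \eqref{product} and \eqref{sharp}, the term containing $v^\sharp$ obeys the claimed bound. After integration by parts, every other term is at most $C(n,W^*)\norm\varphi_{C^2}$.

A set that is bounded in these two norms is relatively compact in $L^2((0,T)\times Q)$ \cite[Corollary 4]{Simon}. We combine this with Markov's inequality for all $n,T\in\mathbb N$, and use $|u_{\kappa,i}|\le M$ near the wall. It follows that the laws of $(\tilde u_\kappa,W)$ are tight on the Polish space
\[
L^2_{\loc}\bigl([0,\infty)\times\overline\Pi\bigr)^d\times C\bigl([0,\infty)\bigr)^d.
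\]
The map $(\tilde u,W)\mapsto(u,W)$ is continuous on this space, so the laws of $(u_\kappa,W)$ are tight as well.

By the Prokhorov and Skorokhod theorems, along a sequence $\kappa\to0$ there are copies $(u_\kappa,W_\kappa)$ on a common probability space that converge almost surely to some $(u,W)$. For each $t$, the pair $(u_\kappa\mathbf 1_{[0,t]},W_\kappa|_{[0,t]})$ is independent of the increments of $W_\kappa$ after time $t$. Independence is preserved under convergence in law. Hence $W$ is a Wiener process for the usual augmentation of the filtration generated by $(u\mathbf 1_{[0,t]},W|_{[0,t]})$. Taking one-sided Lebesgue limits in time gives a progressively measurable version of $u$.

\step{III}
Finally, we pass to the limit. By lower semicontinuity, $u$ inherits the bounds of Step I and of Theorem \ref{thm:reg}. In particular, its zero extension is locally $H^1$ in $y$, which is the no-slip condition. Lemma \ref{lem:spaces} i) and iii) then give the regularity stated in Theorem \ref{thm:main}.

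Let $S\in C^2(\R)$ be convex with $S(0)=0$. Then $S$ is the sum of a linear function and a multiple of an element of $\mE$. So $\nt{S(u_{\kappa,i})}_{r,-1/2}$ is bounded, which gives Definition \ref{def:sol} ii). Dominated convergence gives $\nt{S(u_{\kappa,i})-S(u_i)}_{0,0}\to0$. Since $r>\frac12$, interpolation yields
\begin{equation}\label{strong}
\nt{S(u_{\kappa,i})-S(u_i)}_{\frac12,-\frac12}\to0,\qquad
\nt{u_\kappa-u}_{\frac12,-\frac12}\to0.
\end{equation}
Write $u^\sharp_\kappa-u=\mathcal R_\kappa(u_\kappa-u)+(\mathcal R_\kappa u-u)$. By \eqref{sharp} and the sentence after it,
\begin{equation}\label{strong2}
\nt{u_\kappa^\sharp-u}_{0,0}+\nt{u^\sharp_\kappa-u}_{\frac12,-\frac12}\to0.
\end{equation}

Test \eqref{approx} with $S'(\tilde u_{\kappa,i})\varphi$, and discard the nonnegative tangential dissipation. This gives \eqref{entropy} for $(u_\kappa,W_\kappa)$, with two changes. The advecting field is $(u_\kappa^\sharp,v_\kappa^\sharp)$, and there is an extra term $\kappa\iint S(u_{\kappa,i})\Delta_x\varphi^{W_\kappa}=O(\kappa)$.

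Almost surely, $\varphi^{W_\kappa}\to\varphi^W$ uniformly, together with all spatial derivatives. By \eqref{product}, \eqref{strong} and \eqref{strong2}, along a subsequence and almost surely,
\[
\int_0^T\bigl\langle v_\kappa^\sharp S(u_{\kappa,i}),\pa_y\varphi^{W_\kappa}\bigr\rangle\,dt
\longrightarrow\int_0^T\bigl\langle vS(u_i),\pa_y\varphi^W\bigr\rangle\,dt.
\]
All other terms except the dissipation converge, by the strong $L^2_{\loc}$ convergence of $u_\kappa$ and $u^\sharp_\kappa$.

By Fatou's lemma, for almost every $\omega$ there is a further subsequence along which $\pa_yu_\kappa(\omega)$ is bounded in $L^2((0,T)\times\Pi)$. It then converges weakly to $\pa_yu(\omega)$. The weights $S''(u_{\kappa,i})\varphi^{W_\kappa}$ are nonnegative and bounded, and they converge in measure. So the dissipation is lower semicontinuous, and \eqref{entropy} follows.
\end{proof}

\section{Discussion}\label{sec:discussion}

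\subsection*{(i) The It\^o form}
By \eqref{entropy} with $S(\lambda)=\pm\lambda$, and by \eqref{product}, $\tilde u$ is absolutely continuous in time with values in $H^{-m}_{\loc}(\Pi)$. For $\varphi\in C_c^\infty(\Pi)$, apply It\^o's formula to $\int u_i\varphi=\int\tilde u_i\tilde\varphi$. This gives the usual weak formulation,
\begin{align*}
d\int u_i\varphi
&=\Bigl[\int u_i\Bigl(u\cdot\nabla_x\varphi+\pa_y^2\varphi+\frac{\eps^2y^2}2\Delta_x\varphi\Bigr)
+\langle vu_i,\pa_y\varphi\rangle+U_i'\int\varphi\Bigr]dt\\
&\qquad+\eps\sum_{j=1}^d\Bigl(\int y\,u_i\,\pa_{x_j}\varphi\Bigr)dW_j.
\end{align*}
The correction $\frac12\eps^2y^2\Delta_x$ is not a tangential viscosity. In every entropy balance it is cancelled by the quadratic variation of the martingale term. The gain in Theorem \ref{thm:reg} comes from the interaction of the shear with $\pa_y^2$.

\subsection*{(ii) A deterministic consequence}
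The weak formulation makes sense for a fixed continuous path $\gamma$ in place of $W$.

\begin{corollary}
Suppose that {\rm({\bf a})} and {\rm({\bf b})} hold. For Wiener-almost every path $\gamma$, the deterministic system obtained from \eqref{prandtl} by replacing $W$ with $\gamma$ has a global weak solution.
\end{corollary}

\begin{proof}
Almost surely, the norms in Definition \ref{def:sol} i) are finite for all $T\in\mathbb N$, and so is $\int_0^T\norm{\phi u}^2_{1/2,-1/2}\,dt$. Almost surely, the weak formulation also holds for a countable dense set of test functions. By \eqref{product}, it then holds for all of them. The pairs $(u,\gamma)$ with these properties form a Borel set. Its projection onto the second factor is analytic, hence measurable, and it has full Wiener measure.
\end{proof}

\subsection*{(iii) The choice of exponents}
Suppose the threshold is taken to be $L=N^s$. Then \eqref{block2} would put $\psi$ in $H^{a,1/2}$ for $a<3s/2$. The product $uv$ requires $a\ge\frac12$, and so $s>\frac13$. On the other hand, the first estimate of Step IV in Section \ref{sec:regularity} costs about $N^{1-3s/2}$, while \eqref{ito} allows $N^{2-4s}$. This requires $s<\frac25$. The argument works because these two conditions are compatible, and $\frac38$ is a convenient value between them. We do not expect the exponents in Theorem \ref{thm:main} to be optimal.

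\subsection*{(iv) What remains open}
The factor $\eps^2$ in \eqref{ito} makes our bounds blow up as $\eps\to0$. Existence of weak solutions to the deterministic system for general data therefore remains open, and so does uniqueness for $\eps\ne0$. We have also assumed that the outer flow is independent of $x$, which is what makes it compatible with a uniform shear. A general outer flow would call for a noise profile that decays as $y\to\infty$. We have not treated that case.

\end{document}
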